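\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\oW}{\overline{\mathcal W}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\hW}{\widehat{W}}
\newcommand{\tY}{\widetilde{Y}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Conv}{Conv}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\re}{Re}
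\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\sym}{sb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Theorem]{Remark}

\title[Categorical actions from Hamiltonian reduction]{Categorical actions from Hamiltonian reduction and simple modules for truncated shifted Yangians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Neighbouring truncated shifted Yangians are related by quantum Hamiltonian reduction. We prove that sending the value of the moment map to infinity, in the sense of nearby cycles, turns this reduction into a categorical action of the Langlands dual Lie algebra on category $\cO$. The dot of the quiver Hecke algebra acts by monodromy. This solves a problem of Kamnitzer, Pham and Weekes, for all symmetrizable Kac--Moody algebras and all parameters. As an application, we classify the simple objects of category $\cO$ for truncated shifted Yangians of every finite type.
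\end{abstract}
\maketitle

\section{Introduction}

\subsection{Hamiltonian reduction}
The generalized affine Grassmannian slice $\oW^\lambda_\mu$ of a semisimple Lie algebra $\g$ is a geometric model for the weight space $V(\lambda)_\mu$ of the Langlands dual algebra $\g^\vee$. It is quantized by the truncated shifted Yangian $Y^\lambda_\mu(\bR)$. Kamnitzer, Pham and Weekes \cite{KPW} showed that $\oW^\lambda_{\mu+\alpha_i^\vee}$ is a Hamiltonian reduction of $\oW^\lambda_\mu$ by the additive group, and they quantized this statement in type A.

Their aim, explained in \cite[Section 1.5]{KPW}, was to obtain from this reduction a categorical $\g^\vee$-action on the categories $\cO_\mu$ of the algebras $Y^\lambda_\mu(\bR)$. They left this open. They also left open how the reduction is related to the restriction functors later constructed in \cite{KWWY}. We solve both problems.

Throughout, $\g$ may be any symmetrizable Kac--Moody algebra. Then $Y^\lambda_\mu(\bR)$ means the quantized Coulomb branch of a quiver with symmetrizers and arbitrary masses (Section \ref{se:algebras}). We first need the reduction itself in this generality.

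\begin{Theorem}\label{th:reduction}
Suppose that $\mu+\alpha_i^\vee\le\lambda$, and let $z=E_i^{(1)}$. There is an isomorphism
$$Y^\lambda_\mu(\bR)[z^{-1}]\cong \Diff(\C^\times)\otimes Y^\lambda_{\mu+\alpha_i^\vee}(\bR)$$
under which $z$ is the coordinate on $\C^\times$ and $E_i^{(2)}z^{-1}=d_i z\partial_z$.
\end{Theorem}

Outside type A, such an isomorphism was obtained in \cite{KPW} conditionally on a reducedness conjecture, which has since been disproved \cite{BHY}. We deduce the general case from their theorem for $\mathfrak{sl}_2$.

\subsection{Nearby cycles}
The obvious functor attached to the reduction is $M\mapsto M/(z-1)M$. A classical example shows why it is the wrong one. For $\mathfrak{sl}_2$, in the coordinates of \cite[Section 5.4]{KPW}, reduction at level $z$ sends the attracting set of $\oW^2_{-2}$ to a curve in the quadric cone $\oW^2_0$:
$$\begin{bmatrix}1& z(t+s)\\0&t^2\end{bmatrix}\longmapsto
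\begin{bmatrix}t-s&-zs^2\\ z^{-1}&t+s\end{bmatrix},\qquad s\in\C .$$
This curve does not lie in the attracting set. As $z\to\infty$, however, it degenerates to twice the attracting line.

We therefore keep all levels at once. By Theorem \ref{th:reduction}, $M[z^{-1}]$ is a $D$-module on $\C^\times$ with a commuting action of $Y^\lambda_{\mu+\alpha_i^\vee}(\bR)$, and its fibres are the reductions of $M$. We define
$$\cE_iM=\text{the nearby cycles of $M[z^{-1}]$ at $z=\infty$}.$$

\begin{Theorem}\label{th:nearby}
These nearby cycles exist for every $M\in\cO_\mu$, and they define an exact functor $\cE_i:\cO_\mu\to\cO_{\mu+\alpha_i^\vee}$. It is isomorphic to the functor which takes the stable Gelfand--Tsetlin weight spaces of $M$ as one coordinate of colour $i$ tends to $+\infty$.
\end{Theorem}

The restriction functors of \cite{KWWY} are built from these stable weight spaces. So Theorem \ref{th:nearby} supplies the missing relation between the two constructions.

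\subsection{The categorical action}
The following is our main theorem.

\begin{Theorem}\label{th:action}
For every symmetrizable $\g$, all masses and all parameters $\bR$, the functors $\cE_i$ have exact biadjoints $\cF_i$. They define an integrable action of the Kac--Moody $2$-category of $\g^\vee$ on $\cO(\bR)=\bigoplus_\mu\cO_\mu$. The dot on $\cE_i$ is the monodromy $\exp(2\pi\sqrt{-1}\,z\partial_z)$.
\end{Theorem}

Monodromy accounts for the Langlands dual. The relations of a Yangian involve linear forms $w-w'$ in variables which are shifted by different steps $d_i,d_j$. In terms of monodromies these forms become binomials such as $X^2-X'$, and these binomials define the non-symmetric quiver Hecke algebra of $\g^\vee$.

Categorical actions were previously obtained through equivalences with KLRW algebras, in \cite{KTWWY2} for simply-laced types and in \cite{KWWY} for symmetric ones. In non-symmetric finite type, Varagnolo and Vasserot \cite{VV} relate integral category $\cO$ of the $K$-theoretic Coulomb branch to tensor product algebras, and obtain an action of an unfolded simply-laced Lie algebra. Our proof is the same in all types and uses no categorification theorem for KLRW algebras.

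\subsection{Simple modules}
A simple object of $\cO(\bR)$ is determined by its lowest weight, which is a configuration of coloured points in $\C$. Let $\cB(\bR)$ be the set of lowest weights. In Section \ref{se:crystal} we define explicit operators $\tilde e_{i,c},\tilde f_{i,c}$, for $c\in\C/d_i\Z$, which remove or add a point by a bracketing rule depending on $\bR$.

\begin{Theorem}\label{th:simples}
\begin{enumerate}
\item[(a)] The crystal operators which the categorical action induces on $\cB(\bR)$ are $\tilde e_{i,c}$ and $\tilde f_{i,c}$.
\item[(b)] Suppose that the quiver has no oriented cycles and that the masses vanish. (In finite type this can always be arranged.) List the parameters in order of increasing real part, and let $\bR_k$ consist of the first $k$ of them. Then $\cB(\bR_0)=\{\emptyset\}$, and $\cB(\bR_k)$ is the closure of $\cB(\bR_{k-1})$ under the operators $\tilde f_{i,c}$ for $\bR_k$.
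\end{enumerate}
\end{Theorem}

In simply-laced type, $\cB(\bR)$ is the product monomial crystal, as conjectured in \cite{KTWWY1} and proved in \cite{KTWWY2}. There our recursion is close to the Demazure formula of Gibson \cite{Gi}. For the other finite types, in the quantum affine setting, there is a conjecture of Hernandez \cite{He} and a partly conjectural rule of \cite{VV}, verified there in type $B_2$. We do not compare those formulations with ours. The simply-laced product rule itself fails in type $B_2$ (Section \ref{se:B2}).

\subsection{Coproducts}
The proof of Theorem \ref{th:simples} uses tensor products. The method behind Theorem \ref{th:reduction} provides them in all types.

\begin{Theorem}\label{th:coproduct}
There are homomorphisms to a completed tensor product
$$\Delta:Y^{\lambda^1+\lambda^2}_{\mu^1+\mu^2}(\bR^1\sqcup\bR^2)\longrightarrow Y^{\lambda^1}_{\mu^1}(\bR^1)\,\widehat\otimes\, Y^{\lambda^2}_{\mu^2}(\bR^2)$$
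which define biexact functors $\cO(\bR^1)\times\cO(\bR^2)\to\cO(\bR^1\sqcup\bR^2)$, multiplicative on characters. They make $\bigoplus_\bR K_\C(\cO(\bR))$ a commutative ring on which $\g^\vee$ acts by derivations.
\end{Theorem}

In ADE types, statements of this kind are proved in \cite{KLLPW} for the coproduct of \cite{FKPRW}. We make no claim about coassociativity of $\Delta$, or about its agreement with that coproduct.

\subsection{Sources of the methods}
We describe our algebras by residue conditions, as in \cite{GKV}. The bases indexed by paths and the completed category of weights follow Webster \cite{We1} and \cite{DFO}. Presenting $\cF_i$ as a quotient of one induced module by another is the idea of Kang and Kashiwara \cite{KK}. The relation between quiver Hecke algebras with non-nilpotent dots and unfolded quivers is due to Webster \cite{We2}. Theorem \ref{th:nearby} is analogous to the description of the Jacquet functor by nearby cycles in \cite{ENV}.

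\section{Truncated shifted Yangians}\label{se:algebras}

\subsection{Notation}
Fix a finite quiver without loops, with vertex set $I$, and positive integers $d_i$. Let $n_{ij}$ be the number of arrows joining $i$ and $j$, and let $d_{ij}=\gcd(d_i,d_j)$. Put $a_{ii}=2$, and $a_{ji}=-n_{ij}d_i/d_{ij}$ for $i\ne j$. Every symmetrizable generalized Cartan matrix arises in this way. Let $\g$ be the Kac--Moody algebra with $\langle\alpha_j^\vee,\alpha_i\rangle=a_{ji}$.

Fix a \textbf{mass} $m_h\in\C$ for each arrow $h$, a dominant coweight $\lambda$, and \textbf{parameters} $\bR=(R_i)$, where $R_i$ is a multiset of $\langle\lambda,\alpha_i\rangle$ complex numbers. Let $\mu=\lambda-\sum v_i\alpha_i^\vee$ with $v_i\ge0$, and write $\mu_i=\langle\mu,\alpha_i\rangle$.

Choose a set $S=\bigsqcup S_i$ with $|S_i|=v_i$. We say that $r\in S_i$ has colour $i$, and we put $d_r=d_i$. Let $W$ be the group of colour-preserving permutations of $S$, and let
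$$P=\C[w_r:r\in S],\quad \Lambda=P^W,\quad \bw=\sum_r w_r,\quad \LL=\prod_r d_r\Z,\quad \hW=\LL\rtimes W.$$
The group $\hW$ acts on $\C^S$. We write $u^\nu$ for translation by $\nu\in\LL$, so that $u^\nu w_r=(w_r-\nu_r)u^\nu$, and $u_r$ for translation by $d_r$ in the coordinate $r$. Let $\cD=\C(w)\rtimes\LL$. A \textbf{mirror} is a hyperplane $H$ with equation $\alpha_H=w_r-w_s-kd_r$, where $r\ne s$ have the same colour and $k\in\Z$. Its reflection is $s_H\in\hW$.

The \textbf{matter functions} $\chi$, with their steps $d_\chi$, are
\begin{align*}
\chi&=w_r-w_s-m_h,& d_\chi&=d_{ij}&&(h:i\to j,\ r\in S_i,\ s\in S_j),\\
\chi&=w_r-\rho,& d_\chi&=d_i&&(\rho\in R_i,\ r\in S_i).
\end{align*}
Write $\dot\chi$ for the linear part of $\chi$. For $g\in u^\nu W$ put
$$\kappa_g=\kappa_\nu=\prod_\chi\ \prod_{0<k\le-\dot\chi(\nu)/d_\chi}(\chi+kd_\chi).$$
Then $\kappa_{gg'}$ divides $\kappa_g\, g(\kappa_{g'})$. Since there are no loops, $\kappa_g$ does not vanish identically on any mirror.

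\subsection{The algebras}
\begin{Def}\label{def:Y}
Let $\tY$ be the set of finite sums $D=\sum f_g\,g\in\C(w)\rtimes\hW$ such that
\begin{enumerate}
\item each $f_g/\kappa_g$ has at most simple poles, all along mirrors;
\item $f_g+f_{s_Hg}$ has no pole along $H$, for each mirror $H$.
\end{enumerate}
Let $Y=Y^\lambda_\mu(\bR)$ be the set of $W$-invariant elements $\sum f_\nu u^\nu\in\cD$ which satisfy (1), and for which $f_\nu+f_{s_H\nu}$ has no pole along $H$.
\end{Def}

An operator with poles only along mirrors preserves $P$ if and only if its poles are simple and (2) holds. Indeed, by interpolation and Krull's intersection theorem at a general point of $H$, it creates no pole along $H$ exactly when no operator $f_g+f_{s_Hg}s_H$ does. Testing on $1$ and $\alpha_H$ gives the conditions. They suffice because $\alpha_H$ divides $(1-s_H)f$.

Hence $\tY$ is an algebra containing the matrix algebra $\End_\Lambda(P)$. If $e\in\C W$ is the symmetrizing idempotent, then $e\tY e=Ye$. So $Y$ is an algebra, and it is Morita equivalent to $\tY$ by $M\mapsto\widetilde M=P\otimes_\Lambda M$.

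Fix $o\in\R^S$ with distinct coordinates of absolute value less than $1/4$. The Bruhat order on $\hW$ is generated by the relations $s_Hg<g$, for $H$ separating $g(o)$ from $o$.

\begin{Lemma}\label{le:flagbasis}
The left $P$-module $\tY$ has a basis
$$T_g=\frac{\kappa_g}{\prod_H\alpha_H}\,g+\sum_{g'<g}f_{g'}\,g'\qquad(g\in\hW),$$
where $H$ runs over the mirrors separating $g(o)$ from $o$.
\end{Lemma}
\begin{proof}
For $\xi,\xi'\in\R^S$, let $\kappa(\xi,\xi')$ be the product of $\chi+kd_\chi$ over the pairs $(\chi,k)$ with
$$\dot\chi(\xi)+kd_\chi\le\tfrac12<\dot\chi(\xi')+kd_\chi .$$
This is $\hW$-equivariant, and $\kappa(g(o),o)=\kappa_g$. Moreover $\kappa(\xi,\xi'')$ divides $\kappa(\xi,\xi')\kappa(\xi',\xi'')$, with equality if $\xi'$ lies on the segment $[\xi,\xi'']$.

Take a general point $\xi_0$ near $g(o)$. The segment from $\xi_0$ to $o$ meets mirrors $H_1,\dots,H_l$ one at a time, at points $\xi_1,\dots,\xi_l$. With $\partial_k=\alpha_{H_k}^{-1}(1-s_{H_k})$, put
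$$T_g=\kappa(\xi_l,o)\,\partial_l\,\kappa(\xi_{l-1},\xi_l)\cdots\partial_1\,\kappa(\xi_0,\xi_1)\,g .$$
This preserves $P$. On expanding it, the term with no reflection is the stated leading term. Any other term involves a proper subword $g'$ of a reduced word for $g$. Its numerator is the product of the $\kappa$'s along a folded path from near $g'(o)$ to $o$, so it is divisible by $\kappa_{g'}$. Thus $T_g\in\tY$.

If $g$ is maximal in the support of $D\in\tY$, then by (2) the coefficient $f_g$ can have a pole along $H$ only if $s_Hg<g$. So we may subtract a multiple of $T_g$ and use induction.
\end{proof}

For $\nu\in\LL$, let $\delta_\nu$ be the product of $w_r-w_s-kd_r$ over all $r,s$ of the same colour and all $0\le k<(\nu_r-\nu_s)/d_r$.

\begin{Lemma}\label{le:basis}
If $\nu$ has maximal Euclidean norm in the support of $D\in Y$, then $f_\nu\in(\kappa_\nu/\delta_\nu)P^{W_\nu}$. For each $f\in P^{W_\nu}$ there is an element $D_\nu(f)\in Y$ supported in $\Conv(W\nu)$ with $f_\nu=f\kappa_\nu/\delta_\nu$. Any choice of such elements spans $Y$.
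\end{Lemma}
\begin{proof}
A pole of $f_\nu$ along $H$ requires $s_H\nu\ne\nu$ and $|s_H\nu|\le|\nu|$. These $H$ are exactly the factors of $\delta_\nu$, which proves the first claim.

For the second, let $g$ be minimal in $Wu^\nu W$. After conjugating $\nu$ and $f$, we may assume that $g(0)=\nu$. By minimality, the mirrors separating $g(o)$ from $o$ are those strictly separating $\nu$ from $0$. They give the factors of $\delta_\nu$ with $k>0$. Let $\delta^0$ be the product of the factors with $k=0$. The operator $\sum_{\omega\in W}\omega\circ(f/\delta^0)$ preserves $P$, so
$$\frac1{|W_\nu|}\sum_{\omega\in W}\omega\,\frac{f}{\delta^0}\,T_g\,e\ \in\ e\tY e .$$
Up to sign this is the required element, since $g'<g$ implies $g'(0)\in\Conv(W\nu)\smallsetminus W\n u$. The last claim follows by induction on the norm.
\end{proof}

Let $Y^\pm\subset Y$ be the subalgebra of elements supported on $\{\nu:\pm\nu_r\ge0\text{ for all }r\}$.

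\begin{Corollary}\label{co:basis}
\begin{enumerate}
\item[(a)] $Y=Y^+Y^-$.
\item[(b)] The algebra of a disjoint union of quivers is the tensor product of their algebras.
\item[(c)] Let $S^\circ$ be a union of some of the $S_j$. The symmetric polynomials in the variables of $S^\circ$ are central in the subalgebra supported on $\{\nu|_{S^\circ}=0\}$. The quotient of this subalgebra at a point $p^\circ$ is the algebra on $S\smallsetminus S^\circ$ defined by the $\kappa_\nu$ evaluated at $p^\circ$.
\end{enumerate}
\end{Corollary}
\begin{proof}
Write $\nu=\nu^++\nu^-$ as the sum of its positive and negative parts. No root and no $\dot\chi$ takes values of opposite signs on $\nu^+$ and $\nu^-$. So $D_{\nu^+}(f)D_{\nu^-}(f')$ is a choice of $D_\nu(f\,u^{\nu^+}(f'))$. These products of polynomials span $P^{W_\nu}$, as one sees using power sums. This proves (a). In (b) and (c), the natural map matches the leading terms in Lemma \ref{le:basis}.
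\end{proof}

\subsection{Conjugation by Gamma functions}\label{se:gamma}
Let $\Gamma_d(t)=d^{t/d}\,\Gamma(t/d+1)$, so that $\Gamma_d(t)=t\,\Gamma_d(t-d)$. Let $G$ be a product of factors $\Gamma_d(\ell)^{\pm1}$, where $\ell$ is affine and $\dot\ell(\LL)\subset d\Z$. Conjugation by $G$ is an automorphism of $\cD$. It multiplies $f_\nu$ by the rational function $G/u^\nu(G)$.

Suppose that $G$ is invariant under the linear part of $s_H$, and that no $\ell$ is constant on $H$. Then the multipliers for $\nu$ and $s_H\nu$ agree on $H$, so the residue condition along $H$ is preserved.

Put $\chi^*=-\chi-d_\chi$. Up to sign, conjugation by $\Gamma_{d_\chi}(\chi^*)^{-1}$ replaces the contribution of $\chi$ to $\kappa_\nu$ by that of $\chi^*$. In particular, reversing an arrow and adjusting its mass gives an isomorphic algebra.

\begin{Rem}
The quantized Coulomb branch of \cite{BFN,NW} at $\hbar=1$ embeds in $\cD$ by localization. Its image preserves $\Lambda$, has coefficients divisible by the $\kappa_\nu$, and contains all the leading terms of Lemma \ref{le:basis} \cite[Sections 5 and 6]{BFN}. Hence it equals $Y$.

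In finite type, take $m_h=d_{ij}-d_i+\frac12\lcm(d_i,d_j)$ for $h:i\to j$, and replace each $w_r-\rho$ by $(w_r-\rho)^*$. Then the GKLO operators of \cite[Theorem 3.12]{KPW} lie in $Y$, and they generate it by \cite[Theorem A]{Wk} and \cite[Theorem 5.8]{NW}. So $Y$ is the truncated shifted Yangian. Since the Dynkin diagram is a forest, translating the variables and parameters of each colour makes the masses vanish.
\end{Rem}

\section{Quantum Hamiltonian reduction}

\subsection{Symbols}
Let $S=S'\sqcup S''$. Let $Y'$ be the algebra on $S'$ with no parameters, and $Y''$ the algebra on $S''$ with parameters $\bR$. Choose a common multiple $d$ of the $d_r$ with $r\in S'$. Let $\gamma\in\LL$ be equal to $d$ on $S'$ and to $0$ on $S''$. Then $u^\gamma$ is a unit of $Y'$.

Grade $\cD$ by $\deg u^\nu=\sum_{r\in S'}\nu_r$, and let $\widehat\cD$ be the completion which allows degrees tending to $-\infty$. For $0\ne D\in\widehat\cD$, let $D^{\rm top}$ be its component of highest degree, and let $\deg D$ be that degree. Define
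$$\sym(D)=G\,D^{\rm top}G^{-1},\qquad G=\frac{\prod_{r,s}\Gamma_{d_r}(w_r-w_s)}{\prod_{\dot\chi(\gamma)<0}\Gamma_{d_\chi}(\chi^*)},$$
where $r\in S'$ and $s\in S''$ run over pairs of the same colour. The map $\sym$ is multiplicative.

\begin{Lemma}\label{le:symbol}
We have $\sym(Y)\subset Y'\otimes Y''$. The elements $\sym(D)u^{-l\gamma}$, for $D\in Y$ and $l\ge0$, span $Y'\otimes Y''$.
\end{Lemma}
\begin{proof}
Let $\nu$ lie in the support of $D^{\rm top}$, and let $r\in S'$ and $s\in S''$ have the same colour. By $W$-invariance, $\nu_r\ge\nu_s$. If $f_\nu$ has a pole along $H=\{w_r-w_s=kd_r\}$, then $s_H\nu\ne\nu$, and both $s_H\nu$ and $(r\,s)s_H\nu$ lie in the support of $D$. Their degrees are at most $\deg D$, so $0\le k<(\nu_r-\nu_s)/d_r$.

Conjugation by the numerator of $G$ cancels exactly these poles. Conjugation by the denominator replaces some $\chi$ by $\chi^*$ in $\kappa_\nu$, so it creates no poles. The remaining residue conditions are preserved by Section \ref{se:gamma}. With Corollary \ref{co:basis}(b), this proves the first claim.

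Now fix any $\nu$ and take $l\gg0$. The face of $\Conv(W(\nu+l\gamma))$ of highest degree is $\Conv((W'\times W'')\nu)+l\gamma$. Conjugation by $G$ cancels all factors of $\kappa_{\nu+l\gamma}/\delta_{\nu+l\gamma}$ whose linear part is non-zero on $\gamma$. So $\sym(D_{\nu+l\gamma}(f))u^{-l\gamma}$ is a choice of $D_\nu(\pm f)$ for $Y'\otimes Y''$. These elements span by Lemma \ref{le:basis}.
\end{proof}

\subsection{Inverting the moment map}\label{se:reduction}
Suppose that $v_i>0$. Up to a common non-zero scalar, the Yangian generators are
$$E_i^{(k)}=\sum_{r\in S_i}\frac{w_r^{k-1}\kappa_{u_r}}{\prod_{s\in S_i\smallsetminus r}(w_r-w_s)}\,u_r .$$
Put $z=E_i^{(1)}$ and $x=E_i^{(2)}z^{-1}$. We use the following case of \cite[Theorem 1.5]{KPW}. The images of $z$ and $x$ are given by \cite[Theorem 3.10]{KPW}.

\begin{Theorem}[\cite{KPW}]\label{th:KPW}
For $\g=\mathfrak{sl}_2$ and $v\ge1$, there is an isomorphism $Y^0_{-v\alpha^\vee}[z^{-1}]\cong\Diff(\C^\times)\otimes Y^0_{-(v-1)\alpha^\vee}$ with $z\mapsto z\otimes1$ and $x\mapsto z\partial_z\otimes1$.
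\end{Theorem}

\begin{proof}[Proof of Theorem \ref{th:reduction}]
Reverse the arrows ending at $i$, and then forget all arrows and parameters. By Corollary \ref{co:basis}(b), this embeds $Y$ in a tensor product over $j\in I$ of the algebras of Theorem \ref{th:KPW}, with variables rescaled by $d_j$. Up to a common sign, the $E_i^{(k)}$ go to the same elements of the $i$th factor. Therefore $\ad z$ is locally nilpotent on $Y$, so $B=Y[z^{-1}]$ exists. Also $\ad x$ is diagonalizable on the localized tensor product, hence on its subalgebra $B$.

Return to the original orientation. Take $S'=\{0\}$ with $0\in S_i$, and $d=d_i$. Then $Y'=\C\langle w_0,u_0^{\pm1}\rangle$ and $Y''=Y^\lambda_{\mu+\alpha_i^\vee}(\bR)$. We have $B\subset\widehat\cD$, $\sym(x)=w_0$ and $\sym(z)=\pm u_0$. Multiplying $G$ by $\exp(\pi\sqrt{-1}w_0/d_i)$ if necessary, we make the sign positive.

Let $B_k$ be the $k$-eigenspace of $\ad x$. Taking top terms in $[x,D]=kD$ shows that each non-zero $D\in B_k$ has degree $k$. So $\sym$ is linear and injective on $B_k$, and every element of degree $k$ has the same symbol as its component in $B_k$. By Lemma \ref{le:symbol}, these maps add up to an isomorphism $B=\bigoplus B_k\to Y'\otimes Y''$. Finally $Y'=\Diff(\C^\times)$, with $u_0=z$ and $w_0=d_iz\partial_z$.
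\end{proof}

The first tensor factor is generated by the same elements as in \cite{KPW}, and the second is its centralizer. So the decomposition agrees with theirs whenever theirs is defined.

\subsection{Coproducts}
Let $S=S^1\sqcup S^2$ and $\bR=\bR^1\sqcup\bR^2$, with corresponding algebras $Y^1$ and $Y^2$. Grade $Y^1$ by $\ad\bw$. Let $Y^1\widehat\otimes Y^2$ be the completion which allows the degree in $Y^1$ to tend to $-\infty$.

\begin{Proposition}\label{pr:coproduct}
There is a homomorphism $\Delta:Y\to Y^1\widehat\otimes Y^2$ such that $\Delta(\bw)=\bw\otimes1+1\otimes\bw$, and $\Delta(f)-f$ has negative degree for each $f\in\Lambda$.
\end{Proposition}
\begin{proof}
Add a vertex $\infty$ with $d_\infty=\lcm_i(d_i)$ and $v_\infty=1$. Replace each parameter $\rho\in R^1_i$ by an arrow $i\to\infty$ of mass $\rho$. Call the resulting algebra $Y^\infty$, and apply Lemma \ref{le:symbol} to it with $S'=S^1\cup\{\infty\}$.

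The element $z=D_\gamma(1)$ has symbol $\pm u^\gamma$, so it is invertible in $\widehat\cD$. Let $\widehat B$ be the closure of $\bigcup_lY^\infty z^{-l}$. Then $\sym$ identifies $\gr\widehat B$ with $Y'\otimes Y''$. Left multiplication by $z$ is bijective on $\gr\widehat B$, hence on $\widehat B$. It follows that $\widehat B$ is an algebra.

Put $x=D_\gamma(\sum_{r\in S'}w_r)z^{-1}$. Then $\ad x$ acts by $k$ on $\gr_k\widehat B$. By completeness, $\ad x-k$ is bijective on the elements of degree less than $k$. So each element of $\gr_k\widehat B$ has a unique lift to the $k$-eigenspace. These lifts are multiplicative, and they identify $\widehat B$ with $Y'\widehat\otimes Y''$.

Both $w_\infty$ and $\bw$ commute with $x$, so this identification fixes them. Restrict $Y^\infty\to Y'\widehat\otimes Y''$ to the centralizers of $w_\infty$, and set $w_\infty=0$. By Corollary \ref{co:basis}(c) we obtain $\Delta$. The last claim holds because $\sym(f)=f$.
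\end{proof}

\section{Nearby cycles}

\subsection{Weight modules}
A \textbf{configuration} is a finite coloured set $S$ together with $p\in\C^S$. Left and right refer to real parts. The \textbf{class} of a point $r$ is $p_r\bmod d_r\Z$. Two points are \textbf{congruent} if they have the same colour and class. We say that $\chi$ is \textbf{positive} at $p$ if $\re\chi(p)\ge0$, and \textbf{negative} otherwise.

Let $y_r=w_r-p_r$ and $\widehat P_p=\C[[y_r:r\in S]]$. A \textbf{matching} $g:p\to q$ is a bijection of the underlying sets which preserves colours and classes. It acts by $y_r\mapsto y_{g(r)}$. For configurations on the same set, matchings are the elements $g\in\hW$ with $g(p)=q$.

Write $\zeta(t)=\exp(2\pi\sqrt{-1}\,t)$ and $X_r=\zeta(w_r/d_r)\in\widehat P_p$. Matchings permute the $X_r$. For the two kinds of matter function put
$$[\chi]=X_r^{d_r/d_\chi}-\zeta(m_h/d_\chi)X_s^{d_s/d_\chi},\qquad [\chi]=X_r-\zeta(\rho/d_r).$$
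In $\widehat P_q$, this is a unit times $\dot\chi(y)$ if $\chi(q)\in d_\chi\Z$, and it is a unit otherwise. Thus, up to a unit of $\widehat P_q$,
$$\kappa_g=\prod\big\{[\chi]:\ \chi\text{ changes from positive to negative along }g\big\}.$$
From now on we use this normalization.

Let $\cH(p,q)$ be the set of sums $\sum_{g:p\to q}f_g\,g$, with $f_g$ in the fraction field of $\widehat P_q$, which satisfy conditions (1) and (2) of Definition \ref{def:Y}. Here the mirrors are the divisors $y_r=y_s$ with $r,s$ congruent. Composition of operators makes $\cH$ a category.

A \textbf{weight module} is a $Y$-module $M$ which is a direct sum of finite-dimensional generalized weight spaces $M_{[p]}$ for $\Lambda$. Let $M_p$ be the generalized weight spaces of $\widetilde M$ for $P$. Then $M_{[p]}\cong M_p^{W_p}$ and $\dim M_p=|W_p|\dim M_{[p]}$. The \textbf{character} of $M$ is the function $p\mapsto\dim M_p$.

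\begin{Proposition}
The assignment $M\mapsto(M_p)$ is an equivalence from weight modules to linear functors from $\cH$ to finite-dimensional vector spaces.
\end{Proposition}
\begin{proof}
For $D\in\tY$, let $D_{qp}\in\cH(p,q)$ be the sum of its terms with $g(p)=q$. Given a functor, let $D$ act on $\bigoplus_pM_p$ by the matrix $(D_{qp})$.

Conversely, the last paragraph of the proof of Lemma \ref{le:flagbasis} shows that
$$\widehat P_q\otimes_P\tY=\bigoplus_p\cH(p,q).$$
The left side acts by maps $\widetilde M\to M_q$. Modulo any power of the maximal ideal of $\widehat P_q$, the space $\cH(p,q)$ is a finite-dimensional right $\widehat P_p$-module. Hence it kills $M_{p'}$ for $p'\ne p$. This action respects composition on the right with each $D_{qp}$, and so, by continuity, with all morphisms. The two constructions are inverse.
\end{proof}

\begin{Def}
The category $\cO_\mu$ consists of the weight modules whose weights lie in finitely many $\hW$-orbits and have all $\re p_r$ bounded below. We put $\cO_\mu=0$ unless $\mu\le\lambda$.
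\end{Def}

A matching which changes no signs is an isomorphism in $\cH$. So each $\hW$-orbit contains finitely many isomorphism classes, and objects of $\cO_\mu$ have finite length.

\begin{Rem}
This is the usual category of finitely generated modules on which $\bw$ acts locally finitely, with finite multiplicities and spectrum bounded below. Indeed, a weight with a very negative coordinate contains a non-empty cluster lying far to the left of all other points and parameters. Translating this cluster further left changes no signs, so $\bw$ is then unbounded below.
\end{Rem}

\subsection{Lowest weights}\label{se:lowest}
Let $L\in\cO_\mu$ be simple, and let $v\in L$ be a $\Lambda$-eigenvector whose weight $p$ minimizes $\re\bw$. Then $Y^-v=\C v$, so $L=Y^+v$ by Corollary \ref{co:basis}(a). Thus $L_{[p]}=\C v$, and all other weights are obtained from $p$ by moving points to the right. Moreover $L$ is the unique simple quotient of $Y\otimes_{Y^-}\C v$.

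We write $L=L(p)$, and call $p$ its \textbf{lowest weight}. In particular, the characters of the simple objects are linearly independent.

\subsection{Stable weight spaces}
Fix $i\in I$ and $c\in\C/d_i\Z$. For a configuration $p$, let $p^+$ be obtained by adding a point $0$ of colour $i$ and class $c$ \textbf{far to the right}. This means that it lies to the right of all other points, and that each matter function involving it has its limiting sign. Different choices are identified by the identity matching. Define $p^-$ in the same way on the left.

Extending matchings by $0\mapsto0$ does not change $\kappa_g$. Writing $y=y_0$, we get inclusions
$$\cH(p,q)[[y]]\subset\cH(p^\pm,q^\pm).$$
So the formula $(\res_{i,c}M)_p=M_{p^+}$ defines an exact functor $\cO_\mu\to\cO_{\mu+\alpha_i^\vee}$. For a given $M$, it vanishes for all but finitely many $c$. Put $\res_i=\bigoplus_c\res_{i,c}$. It has the natural automorphism $X_0$.

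\subsection{The Kashiwara--Malgrange filtration}
We use the notation of Section \ref{se:reduction}. Let $B_{\le0}=\C\langle x,z^{-1}\rangle\otimes Y''$ be the subalgebra of elements of degree at most $0$.

A \textbf{Kashiwara--Malgrange filtration} at $z=\infty$ on a $B$-module $\cM$ is an exhaustive increasing filtration $(V_a)_{a\in\R}$, right continuous and with a discrete set of jumps, such that
\begin{itemize}
\item each $V_a$ is a finitely generated $B_{\le0}$-module, and $zV_a=V_{a+d_i}$;
\item $\gr^V_a\cM$ is killed by a polynomial in $x$ whose roots have real part $a$.
\end{itemize}
It is unique and functorial when it exists. Indeed, by finite generation any morphism respects such filtrations up to a shift, and comparing eigenvalues removes the shift. The \textbf{nearby cycles} of $\cM$ form the $Y''$-module $\bigoplus_{0\le a<d_i}\gr_a^V\cM$, and the \textbf{monodromy} is $\zeta(x/d_i)$. If $v_i=0$, we put $\cE_i=0$.

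The next statement is a precise form of Theorem \ref{th:nearby}.

\begin{Theorem}\label{th:V}
Let $M\in\cO_\mu$. Let $V_aM$ be the sum of the $M_{[p]}$ such that $\re p_r\le a$ for all $r\in S_i$. Then $V_a=\bigcup_lz^{-l}V_{a+ld_i}M$ is the Kashiwara--Malgrange filtration of $\cM=M[z^{-1}]$. There is a natural isomorphism $\cE_iM\cong\res_iM$ which takes the monodromy to $X_0$.
\end{Theorem}
\begin{proof}
If $D\in Y$ has degree $k$, then $\nu_r\le k$ on its support for all $r\in S_i$. So $DV_aM\subset V_{a+k}M$. It follows that $V_a$ is a $B_{\le0}$-module, and that
$$\gr^V_a\cM=\varinjlim_l\ \gr^V_{a+ld_i}M ,$$
with transition maps given by $z$. On $\gr^VM$, the element $z$ moves a rightmost point of colour $i$ one step to the right. So each element of the limit is represented by a sum of weight vectors whose weights have a point as far to the right as we wish.

Let $m$ be such a vector, of weight $p=(p_0,p')$. Regard it as a $W$-invariant element of $\widetilde M$. Modulo lower terms of the filtration, $Dm$ has only weights $q=(p_0+k,q')$, and
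$$(Dm)_q=|Wp|\,(De)_{qp}\,m_p=|W''p'|\,(D^{\rm top}e'')_{qp}\,m_p .$$
The second equality holds because every matching which occurs fixes $0$. Since $p_0$ is far to the right, $G$ is holomorphic and non-zero at $p$ and $q$. Therefore the isomorphisms
$$M_{[p]}\longrightarrow(\res_{i,p_0}M)_{[p']},\qquad m\longmapsto G\,m_p,$$
intertwine $D$ with $\sym(D)\in Y'\otimes Y''$. Here $u_0$ acts by the identity matching, and $Y''$ acts as on $\res_iM$.

Taking $D=z$ shows that these maps induce an isomorphism
$$\gr^V_a\cM\cong\bigoplus_{\re c=a}\res_{i,c}M .$$
Taking $D=z^lD''$, with $D''\in Y''$ and $l\gg0$, shows that it is $Y''$-linear. Taking $D=xz$ shows that $x$ acts by $c+y_0$. As $\res_iM$ has finite length, $y_0$ is nilpotent on it. This gives the eigenvalue condition and the formula for the monodromy.

It remains to prove finite generation. In $\gr_0B=\C[x]\otimes Y''$, the element $x$ is a root of the image of $\prod_{r\in S_i}(t-w_r)\in\Lambda[t]$. So in any $\gr_0B$-module,
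\begin{equation}\label{eq:roots}
\text{a vector of weight $[p]$ is killed by a power of }\textstyle\prod_{r\in S_i}(x-p_r).
\end{equation}
Let $U$ be the $B_{\le0}$-submodule of $\cM$ generated by finitely many weight vectors which generate $M$. By \eqref{eq:roots}, there is $C$ such that $z^lU/z^{l-1}U$ is killed by a polynomial in $x$ whose roots have real part at least $ld_i-C$. By \eqref{eq:roots} again, a weight vector of $V_aM$ lying in $z^lU$ lies in $z^{l-1}U$ whenever $ld_i-C>a$.

It follows that $V_{-C}\subset U\subset V_a$ for $a\gg0$. Since $V_a/V_{-C}$ has finite length over $Y''$, the module $V_a$ is finitely generated for $a\gg0$. Multiplying by powers of $z$ gives the same for all $a$.
\end{proof}

From now on we identify $\cE_i$ with $\res_i$. We write $\cE_{i,c}$ for its summands and $X$ for the monodromy.

\section{The categorical action}

\subsection{What must be proved}
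We use Rouquier's definition \cite[Section 4.1.3]{Ro}, with the roles of $E$ and $F$ exchanged. We need transformations $\tau_{ij}:\cE_i\cE_j\to\cE_j\cE_i$ which, together with $X$, satisfy the quiver Hecke relations. We also need left adjoints $\cF_i$, with unit $\eta$ and counit $\ev$. Let $\sigma_{ij}$ be the composite
$$\cF_i\cE_j\xrightarrow{\ \eta\ }\cF_i\cE_j\cE_i\cF_i\xrightarrow{\ \tau_{ji}\ }\cF_i\cE_i\cE_j\cF_i\xrightarrow{\ \ev\ }\cE_j\cF_i .$$
We must show that $\sigma_{ij}$ is invertible for $i\ne j$, and that the following maps are invertible on $\cO_\mu$:
\begin{align}
\big(\sigma_{ii},\ (X^k\cF_i)\circ\eta\big)_{0\le k<\mu_i}&:\ \cF_i\cE_i\oplus1^{\oplus\mu_i}\to\cE_i\cF_i&&\text{if }\mu_i\ge0,\label{eq:plus}\\
\big(\sigma_{ii},\ \ev\circ(\cF_iX^k)\big)_{0\le k<-\mu_i}&:\ \cF_i\cE_i\to\cE_i\cF_i\oplus1^{\oplus-\mu_i}&&\text{if }\mu_i\le0.\label{eq:minus}
\end{align}
By Brundan's theorem \cite{Br}, $\cF_i$ is then also right adjoint to $\cE_i$, and the two mates of $X$ agree.

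\subsection{The quiver Hecke relations}
For $i\ne j$ put
$$\Pi_{ij}(X,X')=\prod_{h:i\to j}\big(X^{d_i/d_{ij}}-\zeta(m_h/d_{ij})\,X'^{\,d_j/d_{ij}}\big),$$
and let $Q_{ij}(X,X')=\Pi_{ij}(X,X')\Pi_{ji}(X',X)$. This polynomial is weighted homogeneous. It contains $X^{-a_{ji}}$ and $X'^{\,-a_{ij}}$ with non-zero coefficients. So the $Q_{ij}$ define a quiver Hecke algebra for $\g^\vee$.

The space $(\cE_{i_1}\cdots\cE_{i_n}M)_p$ is a sum of weight spaces of $M$. Their weights are obtained by adding to $p$ points $1,\dots,n$ of colours $i_1,\dots,i_n$ and of all classes, each far to the right of the previous one. For $n=2$, let $(1\,2)$ be the matching which exchanges the added points. Define
$$\tau_{ij}=\Pi_{ji}(X_1,X_2)\,(1\,2)\quad(i\ne j),\qquad \tau_{ii}=\frac1{X_1-X_2}\big((1\,2)-1\big).$$
These are morphisms of $\cH$. In the first case the coefficient is $\kappa_{(1\,2)}$. In the second case no sign changes, and $X_1-X_2$ is a unit times $y_1-y_2$ if the points are congruent and a unit otherwise.

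The $\tau_{ij}$ commute with morphisms in $p$, so they are natural transformations. Their formulas are those of the polynomial representation \cite[Proposition 3.12]{Ro}. Hence they satisfy the quiver Hecke relations for $(Q_{ij})$.

\subsection{Moving one point}
Fix $i$. For a configuration $q$, order $S_i$ from left to right, breaking ties arbitrarily. For $r\in S_i$, let $\cN_r^\pm$ be the set of matter functions in which $w_r$ has coefficient $\pm1$. With $s$ running over $S_i$, put
$$\phi_r^\pm=\frac{\prod_{\chi\in\cN^\pm_r}[\chi]}{\prod_{s\ne r}(X_r-X_s)},\qquad
b_r^+=\frac{\prod'_{\chi\in\cN^+_r}[\chi]}{\prod_{s>r}(X_r-X_s)},\qquad
b_r^-=\frac{\prod'_{\chi\in\cN^-_r}[\chi]}{\prod_{s<r}(X_r-X_s)},$$
where $\prod'$ runs only over the $\chi$ which are negative at $q$. If $r$ is far to the right, then $b_r^+=1$ and $b_r^-=\phi_r^-$. If $r$ is far to the left, then $b_r^+=\phi_r^+$. The $\phi_r^\pm$ are symmetric in the other points, so they commute with morphisms in $q\smallsetminus r$.

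For a morphism $D$, let $D^{r\to s}$ be the sum of its terms with $g(r)=s$.

\begin{Lemma}\label{le:free}
There are $\beta_r^\pm\in\cH((q\smallsetminus r)^\pm,q)$, where the added point is congruent to $r$, such that $(\beta_r^\pm)^{0\to r}=b_r^\pm$. Their other non-zero components $0\to s$ have $s>r$ for $\beta_r^+$, and $s<r$ for $\beta_r^-$. Moreover
$$\cH(p^\pm,q)=\bigoplus_r\beta_r^\pm\circ\cH(p,q\smallsetminus r)[[y]],$$
where $r$ runs over the points congruent to the added one.
\end{Lemma}
\begin{proof}
We treat $\beta^+$; the other case is symmetric. Move the point $r$ from the far right to its place in $q$, stopping in turn at each congruent point $s>r$. For each move, apply the identity matching multiplied by its $\kappa$. At each stop, apply $(X_r-X_s)^{-1}(1-(r\,s))$. In the composite, the term with no transposition is $b_r^+$ times a unit, by which we divide. In any other term, the first transposition sends the moving point to some $s>r$, where it stays.

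Now let $D\in\cH(p^+,q)$, and let $r$ be minimal with $D^{0\to r}\ne0$. Suppose that $g(0)=r$. By the residue condition, $f_g$ has no pole along $y_r=y_s$ for $s<r$. Also $\kappa_g$ is the numerator of $b_r^+$ times $\kappa_{g|_p}$. So $D'=(b_r^+)^{-1}D^{0\to r}$ lies in $\cH(p,q\smallsetminus r)[[y]]$. Subtract $\beta_r^+D'$ and repeat. The sum is direct by triangularity.
\end{proof}

\subsection{The adjoint functor}
Let $N\in\cO_\mu$. For $q$ with one more point of colour $i$, put
$$(\cT N)_q=\bigoplus_{r\in S_i}N_{q\smallsetminus r}((y)),$$
where $y=y_r$ on the summand $r$. Let $D\in\cH(p,q)$. Then $D^{r\to s}$ is an element of $\cH(p\smallsetminus r,q\smallsetminus s)[[y]]$ divided by $\prod_t(y-y_t)$, where $t$ runs over the other points congruent to $s$. This product commutes with all morphisms. It is invertible on $N_{q\smallsetminus s}((y))$, because the $y_t$ act nilpotently. So the matrices $(D^{r\to s})$ make $\cT N$ an $\cH$-module.

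Let $I^+N$ be the submodule generated by all the subspaces $N_p[[y]]\subset(\cT N)_{p^+}$. Let $I^-N$ be generated by all the $\phi_0^+N_p[[y]]\subset(\cT N)_{p^-}$. By Lemma \ref{le:free},
\begin{equation}\label{eq:lattices}
(I^+N)_q=\bigoplus_r\beta_r^+N_{q\smallsetminus r}[[y]],\qquad (I^-N)_q=\bigoplus_r\beta_r^-\phi_r^+N_{q\smallsetminus r}[[y]].
\end{equation}
These are $\C[[y]]$-lattices in $(\cT N)_q$. They are given by block triangular matrices with diagonal entries $b_r^+$ and $b_r^-\phi_r^+$.

Let $\ell_r(q)$ be the order of $b_r^-\phi_r^+/b_r^+$ at $y_r=0$, after the other $y_s$ are set to zero. Explicitly,
\begin{align*}
\ell_r(q)&=n_r(q)-2\,\#\{s<r:\ s\text{ congruent to }r\},\\
n_r(q)&=\#\{\chi\in\cN_r^+:\chi(q)\in d_\chi\Z_{\ge0}\}+\#\{\chi\in\cN_r^-:\chi(q)\in d_\chi\Z_{<0}\}.
\end{align*}
Adding a point far to the right does not change $\ell_r$.

\begin{Proposition}
We have $I^-N\subset I^+N$. The quotient $\cF_iN=I^+N/I^-N$ defines an exact functor $\cO_\mu\to\cO_{\mu-\alpha_i^\vee}$, left adjoint to $\cE_i$, and
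\begin{equation}\label{eq:dim}
\dim(\cF_iN)_q=\sum_{r\in S_i}\ell_r(q)\dim N_{q\smallsetminus r}.
\end{equation}
\end{Proposition}
\begin{proof}
The module $N$ vanishes on configurations with a point far to the left. So at $p^-$ only the summand $r=0$ survives in \eqref{eq:lattices}, and
$$(I^+N)_{p^-}=\phi_0^+N_p[[y]]=(I^-N)_{p^-}.$$
Hence $I^-N\subset I^+N$ and $(\cF_iN)_{p^-}=0$. Comparing the determinants of the two lattices gives \eqref{eq:dim}.

If $q$ is a weight of $\cF_iN$, then $q\smallsetminus r$ is a weight of $N$ and $\ell_r(q)\ne0$ for some $r$. This allows only finitely many classes for $r$. Also $r$ cannot be far to the left. Therefore $\cF_iN$ lies in $\cO_{\mu-\alpha_i^\vee}$. Both $I^\pm$ are exact by \eqref{eq:lattices}, so $\cF_i$ is exact.

By Lemma \ref{le:free} and \eqref{eq:lattices}, $I^+N$ is the sum over all classes of the modules induced from $N[[y]]$ along $p\mapsto p^+$. Thus $\Hom(I^+N,M)=\Hom(N,\cE_iM)$ for $M\in\cO_{\mu-\alpha_i^\vee}$. Each such map kills $I^-N$, since $M_{p^-}=0$.
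\end{proof}

\subsection{The commutation relations}
\begin{proof}[Proof of Theorem \ref{th:action}]
Fix $N\in\cO_\mu$, colours $i,j$, and a configuration $p$. Let $p^c$ be $p$ with a point $0$ of colour $j$ and class $c$ added far to the right. Then $(\cE_j\cF_iN)_p$ is a quotient of
$$J=\prod_c(I^+N)_{p^c}.$$
When $i=j$, put $\Phi=\phi_0^+\phi_0^-$. This is a rational function of $X=X_0$ with values in $\End(N_p)$, and it does not depend on $c$. It is regular and invertible at $X=0$. At infinity, its leading term is a non-zero scalar times $X^{\mu_i}$, because
$$|R_i|+\sum_{k\ne i}n_{ik}\frac{d_i}{d_{ik}}v_k-2v_i=\mu_i .$$
The classes $c$ correspond to the points $\zeta(c/d_i)$ of $\C^\times$, and $y$ is a local coordinate at such a point.

\emph{Step 1: dimensions.} Apply \eqref{eq:dim} to $p^c$ and sum over $c$. The terms with $r\ne0$ add up to $\dim(\cF_i\cE_jN)_p$. If $i=j$ there is also the term $r=0$. The numbers $\ell_0(p^c)$ are the orders of the scalar part of $\Phi$ at the points of $\C^\times$, so their sum is $\mu_i$. Thus
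$$\dim(\cE_j\cF_iN)_p=\dim(\cF_i\cE_jN)_p+\delta_{ij}\,\mu_i\dim N_p .$$
It is therefore enough to prove that our maps are surjective.

\emph{Step 2: the image of $\sigma_{ij}$.} The space $(\cF_i\cE_jN)_p$ is spanned by the classes $t$ of elements $Dm$, where $D\in\cH(p'^+,p)$ and $m\in(\cE_jN)_{p'}$. The vector $m$ lies in weight spaces of $N$ with an added point $1$ of colour $j$. Add a point $2$ of colour $i$ further to the right, in each class, and regard $m$ as lying in the summand $2$ of $\cT N$. By the definition of $\sigma_{ij}$, the element $\sigma_{ij}(t)$ is the class of $D\tau_{ji}m\in J$. Here $D$ acts on $p'$ and the point $1$, while the point $2$ is renamed $0$.

Take $D=\beta_r^+f(y)$, with $f\in\C[[y]]$, and take $m$ of class $c$. In the factor $c$ of $J$, the element $D\tau_{ji}m$ has no components $s<r$. Its $r$-component is $b_r^+f(y)m$, with $b_r^+$ computed for $p^c$. This is because the coefficient of $(1\,2)$ in $\tau_{ji}$ is the factor which the point $0$ contributes to $b_r^+$. In the other factors of $J$ it has at most a $0$-component.

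By the triangularity in \eqref{eq:lattices}, subtracting finitely many such elements from any element of $J$ removes all its components $r\ne0$. If $i\ne j$, this shows that $\sigma_{ij}$ is surjective. If $i=j$, it shows that
\begin{equation}\label{eq:J}
J=\prod_cN_p[[y]]+\operatorname{span}\{D\tau_{ii}m\}.
\end{equation}

From now on let $i=j$. For $\theta=\sum X^k\theta_k\in N_p[X]$, put $\eta(\theta)=\sum(X^k\cF_i)\eta(\theta_k)$. This is the class of the family of Taylor expansions of $\theta$. By \eqref{eq:J} and the Chinese remainder theorem, these elements and the image of $\sigma_{ii}$ span $(\cE_i\cF_iN)_p$.

\emph{Step 3: a relation.} The $0$-component of $D\tau_{ii}m$ comes from the identity term of $\tau_{ii}$. So in each class it is the Laurent expansion of a single rational function,
$$K(t)=D(X-X_1)^{-1}m=\sum_{k\ge0}X^{-k-1}\ev\big((\cF_iX^k)t\big).$$
The last expression is the expansion at infinity. This function is regular at $X=0$.

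Let $\theta\in N_p[X]$. The element $(\beta_0^-\phi_0^+\theta)_c$ of $J$ lies in $I^-N$, so its class is zero. Its $0$-component is $\Phi\theta$. Decompose it by \eqref{eq:J}. We get $\theta'\in\prod_cN_p[[y]]$ and $t\in(\cF_i\cE_iN)_p$ with $\Phi\theta=\theta'+K(t)$.

So $\theta'$ is the expansion of a rational function which is regular on $\C^\times$ and at $0$. Hence it is a polynomial. Since $K(t)$ vanishes at infinity, $\theta'$ is the polynomial part $(\Phi\theta)_+$. We have shown that for each $\theta$ there is $t$ with
\begin{equation}\label{eq:relation}
\sigma_{ii}(t)=-\eta\big((\Phi\theta)_+\big),\qquad K(t)=\Phi\theta-(\Phi\theta)_+ .
\end{equation}

\emph{Step 4: surjectivity.} If $\mu_i\ge0$, every polynomial is the sum of some $(\Phi\theta)_+$ and a polynomial of degree less than $\mu_i$. By Step 2 and \eqref{eq:relation}, the map \eqref{eq:plus} is surjective.

If $\mu_i\le0$, every polynomial has the form $(\Phi\theta)_+$, so $\sigma_{ii}$ is surjective. For $\deg\theta<-\mu_i$, relation \eqref{eq:relation} gives $t\in\ker\sigma_{ii}$ with $K(t)=\Phi\theta$. As $\theta$ varies, the coefficients of $X^{-1},\dots,X^{\mu_i}$ in $\Phi\theta$ take all values. So \eqref{eq:minus} is surjective.

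\emph{Step 5: integrability.} We have $\cE_i^k=0$ on $\cO_\mu$ for $k>v_i$. In the Grothendieck group,
$$[\cF_i\cE_i^kN]=[\cE_i^k\cF_iN]+k(-\mu_i-k+1)[\cE_i^{k-1}N].$$
By induction, $N\ne0$ implies $\cE_i^kN\ne0$ for $k\le-\mu_i$. So $\cO_\mu=0$ unless $v_i+\mu_i\ge0$. Each application of $\cF_i$ lowers $v_i+\mu_i$ by one, so $\cF_i$ is locally nilpotent.
\end{proof}

\subsection{Tensor products}
\begin{proof}[Proof of Theorem \ref{th:coproduct}]
Let $M^1\in\cO(\bR^1)$ and $M^2\in\cO(\bR^2)$. Each vector of $M^1$ is killed by all elements of sufficiently negative degree. So Proposition \ref{pr:coproduct} makes $M^1\otimes M^2$ a $Y$-module. The generalized eigenspaces of $\bw$ are finite-dimensional, and $\Lambda$ acts on them by block triangular matrices. Hence
\begin{equation}\label{eq:shuffle}
\dim(M^1\otimes M^2)_p=\sum_{S=S^1\sqcup S^2}\dim M^1_{p|S^1}\,\dim M^2_{p|S^2}.
\end{equation}
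In particular $M^1\otimes M^2$ lies in category $\cO$. The product \eqref{eq:shuffle} is commutative and associative, and characters determine classes by Section \ref{se:lowest}.

A point far to the right lies in either $S^1$ or $S^2$, so $[\cE_i]$ is a derivation. If $S\smallsetminus r=S^1\sqcup S^2$, then $\ell_r$ is the sum of the corresponding numbers for $(S^1\cup r,\bR^1)$ and $(S^2\cup r,\bR^2)$. By \eqref{eq:dim}, $[\cF_i]$ is also a derivation.
\end{proof}

\section{Simple modules}

\subsection{Two crystals}\label{se:crystal}
Fix $i$ and $c\in\C/d_i\Z$, and let $\cF_{i,c}$ be the summand of $\cF_i$ adjoint to $\cE_{i,c}$. By \eqref{eq:dim}, the commutator of $[\cE_{i,c}]$ and $[\cF_{i,c}]$ acts on $[L(p)]$ by the integer $\ell_0(p^+)$. So these functors form an $\mathfrak{sl}_2$-categorification \cite{CR}, \cite[Section 5.3]{Ro}.

We use the following facts from \cite[Sections 5.2 and 5.4]{CR}. Taking socles of $\cE_{i,c}L$ and $\cF_{i,c}L$ defines operators $\tilde e,\tilde f$ which make the set of simple objects a disjoint union of crystals of finite-dimensional $\mathfrak{sl}_2$-modules. If $\varepsilon(L)=k$, then $k$ is maximal with $\cE_{i,c}^kL\ne0$, and $[\cE_{i,c}^kL]=k!\,[\tilde e^kL]$.

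We now define the combinatorial operators. Let $p$ be a configuration and $a\in\C$. Let $n(a)$ be the number $n_0$ for the configuration obtained by adding to $p$ a point $0$ of colour $i$ at $a$. It depends only on $\bR$ and the points of other colours. Put $m_a=n(a)-n(a-d_i)\ge0$. Let $k_a$ be the number of points of $p$ of colour $i$ at $a$. Call $p$ \textbf{admissible} for $i$ if $k_a\le m_a$ for all $a$.

For admissible $p$, let $a$ run through the class $c$ from left to right. At each $a$, write $m_a-k_a$ closing brackets followed by $k_a$ opening brackets. Match the brackets in the usual way. Then:
\begin{itemize}
\item $\varepsilon(p)$ is the number of unmatched opening brackets;
\item $\tilde e_{i,c}$ removes a point at the first unmatched opening bracket;
\item $\tilde f_{i,c}$ adds a point at the last unmatched closing bracket.
\end{itemize}
An operator gives $0$ if there is no such bracket. This is the tensor product rule for $\mathfrak{sl}_2$-crystals with highest weights $m_a$. The weight of $p$ is $\sum_{a\in c}(m_a-2k_a)=\ell_0(p^+)$.

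\subsection{The rank 1 case}
\begin{Lemma}\label{le:rankone}
Let $I=\{i\}$. Then $\cB(\bR)$ is the set of admissible configurations. If $p$ is admissible and $k=\varepsilon(p)$, then $\varepsilon(L(p))=k$ and $\tilde e^kL(p)=L(\tilde e_{i,c}^kp)$.
\end{Lemma}
\begin{proof}
Here $m_a$ is the multiplicity of $a$ in $\bR$. Let $p$ be a lowest weight, and let $r$ be a point at $a$. Moving $r$ one step to the left and back shows that $y_r^{m_a}$ kills $L(p)_p$. The nil Hecke algebra of the $k_a$ points at $a$ acts on this space, and $y_r^{k_a-1}$ generates its unit ideal. So $k_a\le m_a$.

Conversely, let $p$ be admissible, and write the brackets in every class. Each bracket corresponds to a parameter. For one point and one parameter $a$, there is a module with weights $a,a+d_i,\dots$. For one point and two parameters $a<a'$ in the same class, there is a module with weights $a,\dots,a'-d_i$. Take a module of the first kind for each unmatched opening bracket, and one of the second kind for each matched pair. For the remaining parameters take the module $\C$, with no points. By \eqref{eq:shuffle}, the tensor product $M(p)$ has $L(p)$ as a composition factor.

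By \eqref{eq:shuffle} again, $\cE_{i,c}^{k+1}M(p)=0$. Thus $\varepsilon(L(p))\le\varepsilon(p)$. We have two crystal structures on one finite set, with the same weights. The sum of $\varepsilon$ over the set is determined by the weights, so equality holds for all $p$.

Write $\tilde e^kL(p)=L(p')$. The weights of $\cE_{i,c}^kM(p)$ are obtained from $\tilde e_{i,c}^kp$ by moving points to the right. So $\re\bw(p')\ge\re\bw(\tilde e_{i,c}^kp)$, with equality only if $p'=\tilde e_{i,c}^kp$. On the set of $p$ with given weight and given $k$, the maps $p\mapsto p'$ and $p\mapsto\tilde e_{i,c}^kp$ are bijections onto the same finite set. Summing the inequalities shows that they agree.
\end{proof}

\subsection{The general case}
\begin{proof}[Proof of Theorem \ref{th:simples}]
(a) Let $L=L(p)$. Let $p^\circ$ be the part of $p$ of colours other than $i$, and let $\bw^\circ=\sum_{r\notin S_i}w_r$. Let $L^\flat$ be the generalized eigenspace of $\bw^\circ$ which contains the lowest weight vector. Since $L=Y^+v$, it is the lowest such eigenspace, and all its weights have the same part $p^\circ$.

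The space $L^\flat$ is simple over the centralizer of $\bw^\circ$. By Corollary \ref{co:basis}(a), this centralizer is spanned by products $D^+D^-$ of $\bw^\circ$-homogeneous elements. Such a product kills $L^\flat$ unless both factors move only points of colour $i$. By Corollary \ref{co:basis}(c), $L^\flat$ is therefore a simple module for the algebra obtained by fixing $p^\circ$.

After we reverse the arrows ending at $i$, each matter function of this algebra has the form $w_r-t$. It contributes to $\kappa_\nu$ in the same way as the parameters $t+ld_\chi$ with $0\le l<d_i/d_\chi$. So we obtain the rank one algebra in which $a$ is a parameter of multiplicity $m_a$. By Lemma \ref{le:rankone}, $p$ is admissible.

The part of the character of $\cE_{i,c}^lL$ lying over $p^\circ$ is a fixed multiple of the character of $\cE_{i,c}^lL^\flat$. Let $k=\varepsilon(L)$. The counit $\cF_{i,c}^k\cE_{i,c}^kL\to L$ is non-zero, hence surjective. By \eqref{eq:dim}, $\cE_{i,c}^kL$ then has a weight lying over $p^\circ$. So $k=\varepsilon(L^\flat)=\varepsilon(p)$.

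The lowest weight of $\tilde e^kL$ minimizes $\re\bw^\circ$, so it lies over $p^\circ$. By Lemma \ref{le:rankone}, it equals $\tilde e_{i,c}^kp$. In either crystal, an element is determined by $\varepsilon$ and the top of its string. This proves (a).

(b) Removing a parameter enlarges $Y$, and restricting a module to the smaller algebra preserves its weights. Hence $\cB(\bR_{k-1})\subset\cB(\bR_k)$. By (a), $\cB(\bR_k)$ is stable under the $\tilde f_{i,c}$. It is generated under them by the $p$ such that $\cE_iL(p)=0$ for all $i$. Let $L=L(p)$ be such a module, and let $\rho$ be the last parameter of $\bR_k$.

We claim that in every weight $q$ of $L$, all points have real part less than $\re\rho$. Otherwise, consider the points of $q$ of maximal real part. As there are no oriented cycles, one of them has a colour which receives no arrow from the colours of the others. Since the masses vanish, moving this point far to the right changes no signs. So some $\cE_iL$ is non-zero, a contradiction. For $k=0$, the same argument shows that $p=\emptyset$, and hence $\cB(\bR_0)=\{\emptyset\}$.

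Let $k>0$. Let $\cH_<$ be the full subcategory of configurations whose points all have real part less than $\re\rho$. The functions $w_r-\rho$ are negative on it, so it is the same for $\bR_k$ and $\bR_{k-1}$. By the claim, $L$ is a simple $\cH_<$-module. Induce it to the whole category $\cH$ for $\bR_{k-1}$, and let $L'$ be the simple quotient. This is a weight module which agrees with $L$ on $\cH_<$.

Let $v$ span $L'_{[p]}$. The algebra $Y^-$ moves points to the left, so it sends $v$ to weights in $\cH_<$. Therefore $Y^-v=\C v$, and $L'=Y^+v$. So $L'$ lies in $\cO(\bR_{k-1})$, and $p\in\cB(\bR_{k-1})$.
\end{proof}

\subsection{An example in type $B_2$}\label{se:B2}
By \eqref{eq:shuffle}, the union of elements of $\cB(\bR^1)$ and $\cB(\bR^2)$ lies in $\cB(\bR^1\sqcup\bR^2)$. In simply-laced type every lowest weight arises in this way \cite{KTWWY2}. This is false in general.

Take one arrow $1\to2$ of mass $0$, with $d_1=2$ and $d_2=1$. Write $i_a$ for a point of colour $i$ at $a$, and let $R_1$ be empty. For $R_2=\{0\}$, Theorem \ref{th:simples} gives six lowest weights:
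$$\emptyset,\quad\{2_0\},\quad\{2_0,1_0\},\quad\{2_0,1_1\},\quad\{2_0,1_0,1_1\},\quad\{2_0,1_0,1_1,2_2\}.$$
For $R_2=\{1\}$ we get their translates by $1$, and all the non-empty ones contain $2_1$.

Now let $R_2=\{0,1\}$. The brackets of colour $2$ for $\{2_0,1_1\}$ are an opening bracket at $0$ and closing brackets at $1$ and $2$. So $\{2_0,1_1,2_2\}$ is a lowest weight. It is not in the list above and does not contain $2_1$. Hence it is not a union of lowest weights for the two parameters.

\begin{thebibliography}{KTWWY2}
\bibitem[BHY]{BHY} M.~Besson, J.~Hong and H.~Yu, \emph{Tangent spaces of spherical Schubert varieties and counterexamples to the reducedness conjecture}, arXiv:2603.17273.
\bibitem[BFN]{BFN} A.~Braverman, M.~Finkelberg and H.~Nakajima, \emph{Towards a mathematical definition of Coulomb branches of 3-dimensional $\mathcal N=4$ gauge theories, II}, Adv. Theor. Math. Phys. 22 (2018).
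\bibitem[Br]{Br} J.~Brundan, \emph{On the definition of Kac--Moody 2-category}, Math. Ann. 364 (2016).
\bibitem[CR]{CR} J.~Chuang and R.~Rouquier, \emph{Derived equivalences for symmetric groups and $\mathfrak{sl}_2$-categorification}, Ann. of Math. 167 (2008).
\bibitem[DFO]{DFO} Yu.~Drozd, V.~Futorny and S.~Ovsienko, \emph{Harish-Chandra subalgebras and Gelfand--Zetlin modules}, in Finite-dimensional algebras and related topics, Kluwer, 1994.
\bibitem[ENV]{ENV} M.~Emerton, D.~Nadler and K.~Vilonen, \emph{A geometric Jacquet functor}, Duke Math. J. 125 (2004).
\bibitem[FKPRW]{FKPRW} M.~Finkelberg, J.~Kamnitzer, K.~Pham, L.~Rybnikov and A.~Weekes, \emph{Comultiplication for shifted Yangians and quantum open Toda lattice}, Adv. Math. 327 (2018).
\bibitem[Gi]{Gi} J.~Gibson, \emph{A Demazure character formula for the product monomial crystal}, Algebr. Comb. 4 (2021).
\bibitem[GKV]{GKV} V.~Ginzburg, M.~Kapranov and E.~Vasserot, \emph{Residue construction of Hecke algebras}, Adv. Math. 128 (1997).
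\bibitem[He]{He} D.~Hernandez, \emph{Representations of shifted quantum affine algebras}, Int. Math. Res. Not. (2023).
\bibitem[KLLPW]{KLLPW} J.~Kamnitzer, A.~Labelle, A.~Leroux-Lapierre, T.~Pinet and A.~Weekes, \emph{Category $\cO$ for truncated shifted Yangians and the bi-infinite Bott--Samelson variety}, arXiv:2607.04480.
\bibitem[KPW]{KPW} J.~Kamnitzer, K.~Pham and A.~Weekes, \emph{Hamiltonian reduction for affine Grassmannian slices and truncated shifted Yangians}, Adv. Math. 399 (2022).
\bibitem[KTWWY1]{KTWWY1} J.~Kamnitzer, P.~Tingley, B.~Webster, A.~Weekes and O.~Yacobi, \emph{Highest weights for truncated shifted Yangians and product monomial crystals}, J. Comb. Algebra 3 (2019).
\bibitem[KTWWY2]{KTWWY2} J.~Kamnitzer, P.~Tingley, B.~Webster, A.~Weekes and O.~Yacobi, \emph{On category $\cO$ for affine Grassmannian slices and categorified tensor products}, Proc. Lond. Math. Soc. 119 (2019).
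\bibitem[KWWY]{KWWY} J.~Kamnitzer, B.~Webster, A.~Weekes and O.~Yacobi, \emph{Lie algebra actions on module categories for truncated shifted Yangians}, Forum Math. Sigma 12 (2024).
\bibitem[KK]{KK} S.-J.~Kang and M.~Kashiwara, \emph{Categorification of highest weight modules via Khovanov--Lauda--Rouquier algebras}, Invent. Math. 190 (2012).
\bibitem[NW]{NW} H.~Nakajima and A.~Weekes, \emph{Coulomb branches of quiver gauge theories with symmetrizers}, J. Eur. Math. Soc. 25 (2023).
\bibitem[Ro]{Ro} R.~Rouquier, \emph{2-Kac--Moody algebras}, arXiv:0812.5023.
\bibitem[VV]{VV} M.~Varagnolo and E.~Vasserot, \emph{Representations of shifted affine quantum groups and Coulomb branches}, arXiv:2503.06262.
\bibitem[We1]{We1} B.~Webster, \emph{Koszul duality between Higgs and Coulomb categories $\cO$}, arXiv:1611.06541.
\bibitem[We2]{We2} B.~Webster, \emph{Unfurling Khovanov--Lauda--Rouquier algebras}, arXiv:1603.06311.
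\bibitem[Wk]{Wk} A.~Weekes, \emph{Generators for Coulomb branches of quiver gauge theories}, arXiv:1903.07734.
\end{thebibliography}

\end{document}
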